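\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pj}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tr}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Galilean invariant probabilistic Cauchy theory]
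{A Galilean invariant probabilistic Cauchy theory for the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge 3$, at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge3$, with initial data $\sum_j g_je^{i\xi_j\cdot x}f_j$, where the $g_j$ are independent symmetric random variables and the frequencies $\xi_j$ are arbitrary. We prove almost sure local well-posedness as soon as the profiles $f_j$ are square summable in the scaling critical space $H^{\frac{d-2}2}$, together with small data scattering. This covers the randomization attached to any partition of the frequency space into cubes. For cubes of side $\jb{\xi}^a$, $0\le a\le1$, the regularity needed is $s\ge a\frac{d-2}{2}$, and we show that this is optimal in the solution class. The two endpoints are the Wiener randomization of $L^2$ functions and the deterministic critical theory.
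\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\pm|u|^2u,\qquad u|_{t=0}=u_0,\qquad (t,x)\in\R\times\R^d,\quad d\ge3.
\end{equation}
Two symmetries will guide us: the dilations $u\mapsto\lambda u(\lambda^2t,\lambda x)$ and the Galilean transformations $u\mapsto e^{i\xi\cdot x-it|\xi|^2}u(t,x-2t\xi)$. The dilations single out the exponent $s_c=\frac{d-2}2$. The problem is locally well-posed in $H^{s_c}$ by Cazenave--Weissler \cite{CW}, and ill-posed in $H^s$ for $s<s_c$ \cite{CCT}.

Bourgain \cite{B96} and Burq--Tzvetkov \cite{BT} showed that such barriers can be crossed for random data. On $\R^d$ one usually works with the Wiener randomization \cite{ZF,LM,BOP1}, in which the pieces of a function $\phi$ on the unit frequency cubes are multiplied by independent random variables. The main theorem of B\'enyi--Oh--Pocovnicu \cite[Theorem 1.1]{BOP2} states that \eqref{NLS} is almost surely locally well-posed for the Wiener randomization of $\phi\in H^s$ when
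\[
s>s_d:=\frac{d-1}{d+1}\,s_c .
\]

This range has been enlarged several times. For $d=3$, the exponent $\frac16$ was reached in \cite{BOP3,SSW1}. For $d=4$, Dodson--L\"uhrmann--Mendelson \cite{DLM} obtained $s>\frac13$ and Spitz \cite{Sp} obtained $s>\frac17$. Casteras--F\"oldes--Uraltsev \cite{CFU} used expansions of arbitrary finite order. Pocovnicu--Wang \cite{PW} relied on the dispersive estimate and reached $L^2$ when $d=3$. For $d\ge5$ and general $\phi$, the published results known to us require at least $s>\frac{d-4}2$. Cubes of other sizes have also been used: small cubes of a fixed size in \cite[Theorem 1.4]{BOP2}, and cubes that shrink at high frequency in \cite{SSW2}.

In these works the data are measured in a Sobolev space centered at the zero frequency, which is not Galilean invariant. We look instead for a condition that respects both symmetries. As a consequence, we determine how large the cubes may be for data of a given regularity.

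\subsection{Randomization adapted to the Galilean symmetry}
Fix $\xi_j\in\R^d$ and $f_j\in H^{s_c}(\R^d)$, $j\in\mathbb N$. Let $g_j$ be independent complex random variables which are \emph{symmetric}, in the sense that $g_j$ and $-g_j$ have the same law. We study the random data
\begin{equation}\label{data}
u_0^\omega=\sum_jg_j(\omega)\,e^{i\xi_j\cdot x}f_j .
\end{equation}
No separation of the $\xi_j$ and no orthogonality of the summands is assumed. For the tail bounds only, we shall assume in addition that
\begin{equation}\label{subG}
\sum_j\|f_j\|_{H^{s_c}}^2<\infty\qquad\text{and}\qquad \sup_j\E\, e^{c_0|g_j|^2}\le2\quad\text{for some }c_0>0 .
\end{equation}
Real or complex Gaussian variables and Bernoulli signs satisfy the conditions on $g_j$.

The main example is the following. Let $\mathcal Q$ be a countable family of cubes $Q$, with centers $\xi_Q$ and sides $\ell_Q$. Let $\psi_Q$ be uniformly bounded functions supported in $2Q$, whose supports have bounded overlap. Then
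\begin{equation}\label{cubes}
\phi^\omega=\sum_{Q\in\mathcal Q}g_Q(\omega)\psi_Q(D)\phi
\end{equation}
has the form \eqref{data} with $f_Q=e^{-i\xi_Q\cdot x}\psi_Q(D)\phi$, and
\begin{equation}\label{fQ}
\|f_Q\|_{\dot H^{s_c}}\les\ell_Q^{s_c}\|\psi_Q(D)\phi\|_{L^2}.
\end{equation}
Unit cubes give the Wiener randomization.

\subsection{Main results}
Set $S(t)=e^{it\Delta}$ and
\[
p_0=\tfrac{2(d+2)}d,\qquad p=d+2,\qquad \X(I)=C(I;L^2)\cap L^{p_0}(I\times\R^d)\cap L^{p}(I\times\R^d).
\]
The $L^p_{t,x}$-norm is invariant under both symmetries. For $0<T\le\infty$, we measure the data by
\begin{equation}\label{rho}
\rho_T^2=\sum_j\int_{\R^d}\min(1,T|\xi|^2)^{\frac1{d+2}}\,|\xi|^{d-2}|\widehat{f_j}(\xi)|^2\,d\xi .
\end{equation}
Thus $\rho_\infty^2\sim\sum_j\|f_j\|_{\dot H^{s_c}}^2$, and $\rho_T\to0$ as $T\to0$ if this sum is finite. All the results hold for both signs in \eqref{NLS}.

\begin{theorem}[Almost sure local well-posedness]\label{THM:1}
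Let $d\ge3$, and suppose that $\sum_j|g_j|^2\|f_j\|^2_{H^{s_c}}<\infty$ almost surely. Then \eqref{data} converges in $L^2$ almost surely, and the following hold.
\begin{itemize}
\item[\textup{(i)}] Almost surely, there are $T>0$ and a unique solution $u\in\X((-T,T))$ of \eqref{NLS} with data $u_0^\omega$.
\item[\textup{(ii)}] Under \eqref{subG}, for each $T>0$ this solution exists on $(-T,T)$ outside a set of probability at most $C\exp(-c\rho_T^{-\kappa})$.
\end{itemize}
The constants $C,c,\kappa>0$ depend only on $d$ and $c_0$. In particular, they do not depend on the $\xi_j$.
\end{theorem}

\begin{theorem}[Small data global well-posedness and scattering]\label{THM:2}
Let $d\ge3$ and assume \eqref{subG}. Outside a set of probability at most $C\exp(-c\rho_\infty^{-\kappa})$, the solution belongs to $\X(\R)$, and $S(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{theorem}

\begin{corollary}[Randomization on cubes]\label{COR}
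Let $d\ge3$, and let the $g_Q$ be independent and symmetric, with bounded second moments. Then \eqref{NLS} is almost surely locally well-posed for the data \eqref{cubes} whenever
\begin{equation}\label{cond}
\phi\in L^2\qquad\text{and}\qquad \sum_{Q}\ell_Q^{d-2}\|\psi_Q(D)\phi\|_{L^2}^2<\infty .
\end{equation}
In particular, suppose that $\ell_Q\les\jb{\xi}^a$ on $\supp\psi_Q$, where $0\le a\le1$. Then the conclusion holds for every $\phi\in H^s$ with $s\ge as_c$, and the solution is continuous in $H^s$.
\end{corollary}

For unit cubes, this replaces the condition $s>s_d$ of \cite{BOP2} by $s\ge0$ in every dimension. In the range $s>s_d$ itself, cubes of side $\jb{\xi}^{\frac{d-1}{d+1}}$ suffice. One then needs about $N^{\frac{2d}{d+1}}$ random signs at frequency $N$, instead of $N^d$. For cubes of a fixed side $\mu$, Theorem \ref{THM:2} and \eqref{fQ} give scattering with high probability for any $\phi\in L^2$, once $\mu^{s_c}\|\phi\|_{L^2}\ll1$. This should be compared with \cite[Theorem 1.4]{BOP2}, where $s>s_d$.

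The weight $\ell_Q^{d-2}$ in \eqref{cond} cannot be lowered, for any partition into cubes of side at least one.

\begin{theorem}[Optimality]\label{THM:3}
Let $\mathcal Q$ be a partition of $\R^d$ into cubes with $\ell_Q\ge1$, and let $\psi_Q=\one_Q$. Let the $g_Q$ be independent and identically distributed, with $0<\E|g_Q|^2<\infty$. Given $w_Q>0$ with $\inf_Q w_Q=0$, there is $\phi$ such that
\[
\sum_Qw_Q\,\ell_Q^{d-2}\|\psi_Q(D)\phi\|_{L^2}^2<\infty
\]
and such that, almost surely, \eqref{NLS} with data $\phi^\omega$ has no weak solution in $L^{d+2}((0,T)\times\R^d)$ for any $T>0$. In particular, if $\ell_Q\sim\jb{\xi}^a$ on $Q$, then the range $s\ge as_c$ in Corollary \ref{COR} is sharp.
\end{theorem}

Let us describe the proof of Theorem \ref{THM:1}. We expand the solution in ternary trees, as in \cite{Ch,BOP3,DNY,CFU}. Since the problem is critical, the expansion cannot be stopped at a finite order. Nor can it be summed by the usual Wiener chaos bounds, which grow factorially with the order.

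We therefore give each tree a \emph{scale} $K$, chosen so that the tree involves boundedly many frequency cubes of side $K$, whatever its order. Interactions between distant cubes are weak, by the bilinear Strichartz estimate, and this pays for the increase of the scale. At scale $K$ we use only one random sign for each cube of side $K$, so only chaoses of bounded degree appear. The signs at finer scales are frozen, at the price of Bernstein's inequality at scale $K$. The norms of the coefficients at scale $K$ do not see the signs at that scale. Smallness thus becomes a stopping time condition in $K$, and the estimates close with a single moment. Conditioning on part of the randomness, scale by scale, is also a feature of the random tensor theory of Deng--Nahmod--Yue \cite{DNY}, which is subcritical and conditions on the low frequencies.

\begin{remark}
In \cite{BOP2}, the nonlinear part $u-S(t)\phi^\omega$ lies in $H^{s_c}$. We do not claim this, and at low regularity it already fails for the first iterate; see \cite{SSW1}. For $d=3$, the existence part of Theorem \ref{THM:1} is also within reach of the dispersive argument of \cite{PW}. The main content is for $d\ge4$.
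\end{remark}

\begin{remark}
Part (i) of Theorem \ref{THM:1} needs no moment assumption, but we use symmetry, whereas \cite{BOP2} allows centered subgaussian variables. Our argument does not remove this assumption. We also do not address global existence for large data. Theorem \ref{THM:3} concerns the class $L^{d+2}_{t,x}$ and does not exclude solutions outside it.
\end{remark}

Sections \ref{SEC:2} and \ref{SEC:3} collect the probabilistic and analytic tools. The expansion is set up in Section \ref{SEC:4} and estimated in Section \ref{SEC:5}. Theorems \ref{THM:1} and \ref{THM:2} and Corollary \ref{COR} are proved in Section \ref{SEC:6}, and Theorem \ref{THM:3} in Section \ref{SEC:7}. By time reversal, we consider positive times only. In Sections \ref{SEC:2}--\ref{SEC:5}, implicit constants depend only on $d$.

\section{Probabilistic lemmata}\label{SEC:2}

Let $\sigma_i$ be independent uniform signs, and write $\sigma_O=\prod_{i\in O}\sigma_i$. The first lemma is Bonami's inequality \cite{Bon}. Its second half follows from the first by Minkowski's inequality.

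\begin{lemma}\label{LEM:Bon}
Let $O$ range over sets with at most $n$ elements, and let $2\le q\le r<\infty$. For numbers $h_O$, and for functions $h_O\in L^q$, respectively,
\[
\Big\|\sum_O\sigma_Oh_O\Big\|_{L^r_\sigma}\le r^{\frac n2}\Big(\sum_O|h_O|^2\Big)^{\frac12},\qquad
\Big\|\sum_O\sigma_Oh_O\Big\|_{L^r_\sigma L^q}\le r^{\frac n2}\Big(\sum_O\|h_O\|_{L^q}^2\Big)^{\frac12}.
\]
\end{lemma}

\begin{lemma}\label{LEM:max}
Let $m$ be a measure of mass at most one on a finite set, and suppose that $\|h_j\|_{L^q}^2\le m(\{j\})$. Let $\mathcal A$ be a family of sets of positive measure, any two of which are nested or disjoint. Then, for $r\ge\max(q,4)$ and $q\ge2$,
\[
\Big\|\max_{A\in\mathcal A}\ m(A)^{\frac2r-\frac12}\Big\|\sum_{j\in A}\sigma_jh_j\Big\|_{L^q}\Big\|_{L^r_\sigma}\les r^{\frac12}.
\]
\end{lemma}

\begin{proof}
Fix $i\ge0$. The sets with $2^{-i-1}<m(A)\le2^{-i}$ form at most $2^{i+1}$ chains, since the maximal ones are disjoint and none contains two disjoint such sets. On each chain we use L\'evy's maximal inequality \cite{Kah} and Lemma \ref{LEM:Bon}. The $r$-th power of the left-hand side is then at most
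\[
\sum_{i\ge0}2^{i+1}\cdot2r^{\frac r2}2^{-\frac{ir}2}\cdot2^{(i+1)(\frac r2-2)}=2(2r)^{\frac r2}.\qedhere
\]
\end{proof}

\section{Function spaces and their properties}\label{SEC:3}

Fix $I=[0,T)$, $0<T\le\infty$. From now on $\|\cdot\|_q$ is the norm of $L^q(I\times\R^d)$, and
\[
\I F(t)=\int_0^tS(t-t')F(t')\,dt' .
\]
The letters $\ell,K,L$ denote elements of $2^{\mathbb Z}$. We write $\D_K$ for the dyadic cubes of side $K$, and $\Pj_Q$ for the Fourier multiplier with symbol $\one_Q$. These multipliers are uniformly bounded on $L^q$ for each $1<q<\infty$.

For $y\in C(I;L^2)$, let $\|y\|_V$ be the sum of $\|y\|_{L^\infty_tL^2_x}$ and the $2$-variation of $S(-t)y(t)$ in $L^2$. This is the $V^2_\Delta$-norm of \cite{HHK}. With $p_1=2(d+2)$, we set
\[
\|y\|_{V_\ell}=\ell^{s_c}\|y\|_V,\qquad \|y\|_{Z_\ell}=\ell^{s_c}\|y\|_{p_0}+\ell^{-\frac12}\|y\|_{p_1}.
\]
By H\"older's inequality, $\|y\|_p\les\|y\|_{Z_\ell}$. For $Q\in\D_K$, we also define the seminorm
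\[
\|y\|_{Y_Q}=\sup\Big\{\Big(\frac{\dist(Q,Q')}K\Big)^{\frac18}\|y\,S(t)\Pj_{Q'}g\|_2:\ Q'\in\D_K,\ \dist(Q,Q')\ge K,\ \|g\|_{L^2}\le1\Big\}.
\]

\begin{lemma}\label{LEM:Str}
Let $y$ have spatial Fourier support in a cube of side $2\ell$.
\begin{itemize}
\item[\textup{(i)}] For $p_0\le q\le p_1$, we have $\|y\|_q\les\ell^{\frac d2-\frac{d+2}q}\|y\|_V$. In particular, $\|y\|_{Z_\ell}\les\|y\|_{V_\ell}$. If $y$ is a free solution, the first bound holds with the additional factor $\min(1,T\ell^2)^{1/q}$.
\item[\textup{(ii)}] If the Fourier supports of $y$ and $g$ are at distance at least $R\ge\ell$, then
\[
\|y\,S(t)g\|_2\les(\ell/R)^{\frac14}\|y\|_{V_\ell}\|g\|_{L^2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By the two symmetries, we may assume that $\ell=1$ and that the cube is centered at the origin. The estimates are then the Strichartz estimate and Bourgain's bilinear estimate \cite{B98}, transferred to $V^2_\Delta$; see \cite[Lemma 3.5]{BOP2}. The bilinear estimate gains $N^{-\frac12+}$ on the part of $g$ at frequency $N$, and we sum over dyadic $N\gtrsim R$. The additional factor in (i) comes from Bernstein's inequality and H\"older's inequality in time.
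\end{proof}

\begin{lemma}\label{LEM:LP}
For arbitrary functions $y_\ell$, we have $\|\sum_\ell y_\ell\|_p\les(\sum_\ell\|y_\ell\|_{Z_\ell}^p)^{1/p}$.
\end{lemma}

\begin{proof}
Define $\vartheta$ by $s_c(1-\vartheta)=\vartheta/2$. Then $\frac1p=\frac{1-\vartheta}{p_0}+\frac\vartheta{p_1}$, so $(L^{p_0},L^{p_1})_{\vartheta,p}=L^p$. The claim is the discrete $J$-method description of this space \cite[Chapters 3 and 5]{BL}.
\end{proof}

Let $Q_1,Q_2,Q_3,Q\in\D_K$, with $Q$ meeting $Q_1-Q_2+Q_3$. The \emph{length} of this interaction is the least dyadic $L\ge K$ such that $\dist(Q_i,Q)\le L$ for $i=1,2,3$.

\begin{lemma}\label{LEM:tri}
For an interaction of length $L$, and for any $i\in\{1,2,3\}$,
\[
\|\Pj_Q\I(u_1\overline{u_2}u_3)\|_V\les\Big(\frac KL\Big)^{\frac18}\|u_i\|_{p_0}\prod_{i'\ne i}\big(\|u_{i'}\|_p+\|u_{i'}\|_{Y_{Q_{i'}}}\big).
\]
\end{lemma}

\begin{proof}
Let $i',i''$ be the two other indices. We estimate each increment of $S(-t)\Pj_Q\I(u_1\overline{u_2}u_3)$ by duality and the Cauchy--Schwarz inequality, and sum the squares. This bounds the left-hand side by a constant times
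\[
\|u_iu_{i'}\|_2\sup_{\|g\|_{L^2}\le1}\|u_{i''}S(t)\Pj_Qg\|_2 .
\]
Since $\frac1{p_0}+\frac1p=\frac12$, the first factor is at most $\|u_i\|_{p_0}\|u_{i'}\|_p$, and the second is $\les\|u_{i''}\|_p$. This suffices if $L\les K$.

Suppose that $L\gg K$. The centers satisfy $(\zeta_1-\zeta)-(\zeta_2-\zeta)+(\zeta_3-\zeta)=O(K)$, so at least two of the $Q_{i}$ are at distance $\gtrsim L$ from $Q$. We may thus choose $i''\neq i$ with this property, and use the $Y_{Q_{i''}}$-norm for the second factor.
\end{proof}

The next lemma gives square root cancellation in these norms.

\begin{lemma}\label{LEM:rand}
Let $\ell\le K$, $Q\in\D_K$, and $r\ge2p$. For sets $O$ with at most $n$ elements, let $y_O=\sum_iy_{O,i}$, where each $y_{O,i}$ has Fourier support in the intersection of $Q$ with a cube of side $2\ell$. Set
\[
y=\sum_O\sigma_Oy_O,\qquad A^2=\sum_O\Big(\sum_i\|y_{O,i}\|_{V_\ell}\Big)^2 .
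\]
Then
\[
\Big\|\,\|y\|_{Z_\ell}+(K/\ell)^{\frac18}\|y\|_{Y_Q}\Big\|_{L^r_\sigma}\les r^{\frac n2}A .
\]
If all the $y_{O,i}$ are free solutions, the bound holds with the additional factor $\min(1,T\ell^2)^{1/p_1}$.
\end{lemma}

\begin{proof}
The $Z_\ell$-bound follows from Lemmata \ref{LEM:Bon} and \ref{LEM:Str}, since $p_1=2p$. Let $h=(\sum_O|y_O|^2)^{1/2}$. Let $v=S(t)\Pj_{Q'}g$ be as in the definition of $Y_Q$, and put $R=\dist(Q,Q')$. By the Cauchy--Schwarz and Strichartz inequalities and Lemma \ref{LEM:Str} (ii),
\[
\|yv\|_2^2\le\|hv\|_2\,\big\||y|^2h^{-1}v\big\|_2\les(\ell/R)^{\frac14}A\,\big\||y|^2h^{-1}\big\|_p .
\]
Hence $\|y\|_{Y_Q}^2\les(\ell/K)^{1/4}A\,\||y|^2h^{-1}\|_p$. By Minkowski's inequality and Lemma \ref{LEM:Bon}, the $L^{r/2}_\sigma$-norm of the last factor is at most $r^n\|h\|_p$. Finally $\|h\|_p\les A$, with the additional factor $\min(1,T\ell^2)^{1/p}$ for free solutions.
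\end{proof}

\section{A tree expansion organized by scales}\label{SEC:4}

In this section and the next, we consider a finite sum
\begin{equation}\label{finite}
u_0=\sum_j\varepsilon_je^{i\xi_j\cdot x}f_j ,
\end{equation}
where the $\varepsilon_j$ are independent uniform signs and each $\widehat{f_j}$ has compact support in $\R^d\setminus\{0\}$. Let $f_{j,\ell}$ be the part of $f_j$ with frequencies $\ell/2<|\xi|\le\ell$. We set
\[
z_{j,\ell}=S(t)\big(e^{i\xi_j\cdot x}f_{j,\ell}\big),\qquad c_{j,\ell}=\min(1,T\ell^2)^{1/p_1}\ell^{s_c}\|f_{j,\ell}\|_{L^2},\qquad \rho^2=\sum_{j,\ell}c_{j,\ell}^2 .
\]
Then $\rho\sim\rho_T$, and we may assume $\rho>0$. We fix
\[
\epsilon=\tfrac1{16},\qquad k=32(d+1).
\]

\begin{definition}\label{DEF:tree}
We define \emph{trees} recursively. Each tree $\tr$ has a \emph{scale} $K$, a cube $Q\in\D_K$, and a function $u_\tr$ with Fourier support in $Q$.

(i) A \emph{leaf} is a triple $(j,K,Q)$ with $Q\in\D_K$ and $\Pj_Qz_{j,K}\ne0$. Its function is $\varepsilon_j\Pj_Qz_{j,K}$, and we call $\xi_j$ its \emph{center}.

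(ii) Let $\tr_1,\tr_2,\tr_3$ be trees of scales $\ell_1,\ell_2,\ell_3$. Let $K$ be the least dyadic number with $K\ge2\max_i\ell_i$ such that the three trees have, in total, fewer than $k$ vertices of length $>K$. Let $Q_i\in\D_K$ contain the cube of $\tr_i$. For each $Q\in\D_K$ meeting $Q_1-Q_2+Q_3$, we attach the three trees to a new \emph{vertex}. The resulting tree $\tr$ has scale $K$, cube $Q$, and function
\[
u_\tr=\mp i\,\Pj_Q\I(u_{\tr_1}\overline{u_{\tr_2}}u_{\tr_3}).
\]
The \emph{length} of the new vertex is the length of the interaction $(Q_1,Q_2,Q_3,Q)$.
\end{definition}

The set of trees is deterministic, and there are finitely many trees of scale at most $K$. Formally, $\sum_\tr u_\tr$ solves \eqref{NLS}.

A tree of scale $\ell$ has at most $k$ vertices of length $>\ell$. The multiset $\Lambda$ of these lengths is its \emph{label}. Leaves receive a special label $*$, which counts as the empty multiset in all formulas. We write $L_\Lambda=\max(\Lambda\cup\{\ell\})$.

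For an integer $n\ge0$, let $[n]=n$ if $n\le1$. For $n\ge2$, let $[n]$ be the element of $\{2,3\}$ with the parity of $n$. Then $[n]\le n$ and $[n+n']=[[n]+[n']]$. The \emph{$K$-type} of a tree of scale $\ell\le K$ is the function
\[
\tau(B)=\big[\,\#\{\text{leaves with center in }B\}\,\big],\qquad B\in\D_K .
\]
Its \emph{$K$-index} is $\alpha=(\tau,Q)$, where $Q\in\D_K$ contains the cube of the tree. The $K$-index determines the index at any larger scale; we write $\alpha'\to\alpha$ and $\tau'\to\tau$ for this relation. The number of leaves is odd, so $\sum_B\tau(B)\ge3$ unless the tree is a leaf.

\begin{lemma}\label{LEM:geom}
There is $n_0=n_0(d)$ such that the following hold for trees of scale $\ell\le K$.
\begin{itemize}
\item[\textup{(i)}] The support of the $K$-type has at most $n_0$ elements.
\item[\textup{(ii)}] For each $\tau$, at most $n_0$ cubes $Q$ occur in the $K$-indices $(\tau,Q)$ of all such trees.
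\item[\textup{(iii)}] The centers of the leaves form a set of diameter $O(L_\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Attach to each subtree the center $\zeta$ of its cube. At a vertex of length $L$, we have $|\zeta_i-\zeta|\les L$ and $|\zeta-(\zeta_1-\zeta_2+\zeta_3)|\les\ell$. At a leaf, $|\zeta-\xi_j|\les\ell$.

A downward path contains at most $k+1$ vertices of any given length $L$. Indeed, scales strictly decrease along the path and never exceed the lengths, so at most one of these vertices has scale $L$. The others lie in a single subtree of scale $<L$, which has at most $k$ vertices of length $L$. Therefore $\zeta$ moves by $O(L)$ along any downward path whose vertices have length at most $L$. This gives (iii).

Call a vertex long if its length exceeds $\ell$. Every leaf center is within $O(\ell)$ of the point $\zeta$ attached either to the root or to a child of a long vertex. There are at most $3k+1$ such points, which gives (i).

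For (ii), descend from the root until a leaf or a long vertex is met. In the second case, repeat the procedure from each of the three children. This shows that the point $\zeta$ of the root is within $O(\ell)$ of a signed sum of at most $2k+1$ leaf centers. Hence it is within $O(K)$ of a signed sum of at most $2k+1$ centers of cubes in $\supp\tau$.
\end{proof}

For $\ell\le K$ and a $K$-index $\alpha$, let $y^{\ell,\Lambda}_\alpha$ be the sum of the $u_\tr$ over the trees with scale $\ell$, label $\Lambda$, and $K$-index $\alpha$.

Given signs $(\sigma_B)_{B\in\D_K}$, a \emph{flip at scale $K$} replaces $\varepsilon_j$ by $\sigma_B\varepsilon_j$ whenever $\xi_j\in B$. It acts by
\begin{equation}\label{flip}
y^{\ell,\Lambda}_{(\tau,Q)}\ \longmapsto\ \sigma_{O(\tau)}\,y^{\ell,\Lambda}_{(\tau,Q)},\qquad O(\tau)=\{B:\tau(B)\text{ is odd}\}.
\end{equation}
Let $\F_K$ be the $\sigma$-algebra of the events invariant under the flips at scale $K$. It increases with $K$, and $\E[\,\cdot\,|\F_K]$ is the average over these flips. By \eqref{flip}, every norm of $y^{\ell,\Lambda}_\alpha$ is $\F_K$-measurable when $\alpha$ is a $K$-index.

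\section{Probabilistic nonlinear estimates}\label{SEC:5}

\subsection{Norms of the coefficients}
Let $r\ge r_0(d)$ be a large moment exponent, and put $\gamma=\frac12-\frac3r$. We choose $r_0$ so that
\[
r\ge2p,\qquad 3\gamma\ge1,\qquad 6dn_0/r\le\epsilon/4 .
\]
Implicit constants do not depend on $r$. We introduce the measures
\[
\nu_K=\frac1{2\rho^2}\sum_j\sum_{\ell\le K}\frac\ell K\,c_{j,\ell}^2\,\delta_{\xi_j},\qquad \mu=\sum_K\nu_K .
\]
Then $\mu$ is a probability measure, and $\nu_\ell\le(K/\ell)\nu_K$ for $\ell\le K$. We write $|\nu_K|$ for the mass of $\nu_K$. For a type $\tau$, set
\[
M(\tau)=\prod_{B\in\supp\tau}\mu(B)^{\gamma\tau(B)},\qquad M_\ell(\tau)=M(\tau)\max_{B\in\supp\tau}\Big(\frac{\nu_\ell(B)}{\mu(B)}\Big)^\gamma .
\]
If $\tau$ is the type of a tree of scale $\ell$, then $M_\ell(\tau)>0$. If $\tau=[\tau_1+\tau_2+\tau_3]$ and $\ell\le K$, then
\begin{equation}\label{Mprod}
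M_\ell(\tau_1)M(\tau_2)M(\tau_3)\le M_\ell(\tau)\le(K/\ell)^{\frac12}M_K(\tau).
\end{equation}

For a norm $E$, we define
\[
[y^{\ell,\Lambda}]_{E,K}=\bigg(\sum_{\alpha=(\tau,Q)}\Big(\frac{\|y^{\ell,\Lambda}_\alpha\|_E}{M_\ell(\tau)}\Big)^r\bigg)^{\frac1r}.
\]
The sum runs over the $K$-indices that occur, and $E=Y$ stands for $Y_Q$. The labels carry the weights
\[
w_\ell(\Lambda)=\prod_{L\in\Lambda}\Big(\frac L\ell\Big)^\epsilon,\qquad
W_{\ell,K}(\Lambda)=w_\ell(\Lambda)\prod_{L\in\Lambda}\Big(\frac{\min(L,K)}\ell\Big)^{-\frac\epsilon2}.
\]
Let $\Lambda^K$ consist of the elements of $\Lambda$ that are at least $K$. Then
\begin{equation}\label{W}
w_K(\Lambda^K)\Big(\frac K\ell\Big)^{\frac\epsilon2|\Lambda^K|}\le W_{\ell,K}(\Lambda)\le w_\ell(\Lambda)\Big(\frac{\min(L_\Lambda,K)}\ell\Big)^{-\frac\epsilon2}.
\end{equation}
The argument is run on the following quantities:
\begin{gather*}
a_\ell=\sum_{\Lambda\ne*}w_\ell(\Lambda)[y^{\ell,\Lambda}]_{V_\ell,\ell},\qquad
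b_{\ell,K}=\sum_\Lambda W_{\ell,K}(\Lambda)\Big([y^{\ell,\Lambda}]_{Z_\ell,K}+\Big(\frac K\ell\Big)^\epsilon[y^{\ell,\Lambda}]_{Y,K}\Big),\\
b_\ell=\sup_{K\ge\ell}b_{\ell,K},\qquad \beta_K=\Big(\sum_{\ell<K}b_{\ell,K}^r\Big)^{\frac1r}.
\end{gather*}
Thus $a_\ell$ measures the nonlinear terms at their own scale, and $b_{\ell,K}$ measures all the terms of scale $\ell$ after they are regrouped at scale $K$. Note that $a_K$ and $\beta_K$ are $\F_K$-measurable.

\subsection{Change of scale}
All the probability in the proof is contained in the next statement.

\begin{proposition}\label{PROP:scale}
For every $\ell$ and every $G\in\F_\ell$,
\[
\|\one_Gb_\ell\|_{L^r(\Omega)}\les r^{\frac{n_0}2}\Big(\rho|\nu_\ell|^{\frac1r}+\|\one_Ga_\ell\|_{L^r(\Omega)}\Big).
\]
\end{proposition}

\begin{proof}
In the first three steps we fix $\Lambda\ne*$ and write $y=y^{\ell,\Lambda}$. The norm $L^r_\sigma$ refers to the average over the flips at scale $\ell$.

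\smallskip
\noindent\textbf{Step 1: regrouping with random signs.} We claim that, for $K\ge\ell$,
\begin{equation}\label{step1}
\Big\|[y]_{Z_\ell,K}+(K/\ell)^{2\epsilon}[y]_{Y,K}\Big\|_{L^r_\sigma}\les r^{\frac{n_0}2}(K/\ell)^{\frac\epsilon4}[y]_{V_\ell,\ell}.
\end{equation}
Fix a $K$-index $\alpha=(\tau,Q)$. We have $y_\alpha=\sum_{\alpha'\to\alpha}y_{\alpha'}$, where $\alpha'=(\tau',Q')$ runs over $\ell$-indices. Put
\[
x_\alpha^r=\sum_{\alpha'\to\alpha}\big(\|y_{\alpha'}\|_{V_\ell}/M_\ell(\tau')\big)^r,
\]
so that $\|y_{\alpha'}\|_{V_\ell}\le x_\alpha M_\ell(\tau')$. By \eqref{flip} and Lemma \ref{LEM:geom}, we may apply Lemma \ref{LEM:rand} to $y_\alpha$ with $n=n_0$ and
\[
A\les x_\alpha\mathcal A,\qquad \mathcal A^2=\sum_O\Big(\sum_{\tau'\to\tau,\ O(\tau')=O}M_\ell(\tau')\Big)^2 .
\]
Since $\sum_\alpha x_\alpha^r=[y]_{V_\ell,\ell}^r$, it remains to show that $\mathcal A\les(K/\ell)^{\epsilon/4}M_\ell(\tau)$.

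List $\supp\tau'$ as $B_1',\dots,B_n'$, where $n\le n_0$ and $B_1'$ realizes the maximum in $M_\ell(\tau')$. At the cost of a constant, we may fix $n$, the values $e_i=\tau'(B_i')$, and the cubes $B_i\in\supp\tau$ containing $B_i'$. Then $M_\ell(\tau')=\prod_ih_i(B_i')$, where
\[
h_1=\nu_\ell^\gamma\mu^{\gamma(e_1-1)},\qquad h_i=\mu^{\gamma e_i}\quad(i\ge2).
\]
The contribution to $\mathcal A$ is bounded by a constant times the product of the $\ell^2$-norms of the $h_i$ with $e_i$ odd and the $\ell^1$-norms of the $h_i$ with $e_i=2$. Each norm is taken over the $(K/\ell)^d$ cubes $B_i'\subset B_i$. By H\"older's inequality, it is at most $(K/\ell)^{d(1-2\gamma)}h_i(B_i)$. Moreover $\prod_ih_i(B_i)\le M_\ell(\tau)$, because $\mu\le1$ and $\tau(B)\le\sum_{B_i=B}e_i$. Since $dn_0(1-2\gamma)=6dn_0/r\le\epsilon/4$, we obtain \eqref{step1}.

\smallskip
\noindent\textbf{Step 2: regrouping beyond the largest length.} We claim that, for every choice of signs,
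\begin{equation}\label{step2}
[y]_{Z_\ell,K}\les[y]_{Z_\ell,L_\Lambda}\qquad\text{for }K\ge L_\Lambda .
\end{equation}
By the triangle inequality, and with the same treatment of $x_\alpha$ as in Step 1, it suffices to show that
\[
\sum_{\tau'\to\tau}M_\ell(\tau')\les M_\ell(\tau),
\]
where $\tau'$ now runs over the $L_\Lambda$-types of trees of scale $\ell$ and label $\Lambda$.

List $\supp\tau'$ as $B_1',\dots,B_n'$, this time with multiplicities $\tau'(B')$, so that $3\le n\le3n_0$. We order the list so that $M_\ell(\tau')=\prod_im_i(B_i')^\gamma$, with $m_1=\nu_\ell$ and $m_i=\mu$ for $i\ge2$. By Lemma \ref{LEM:geom} (iii), there are $O(1)$ choices for the positions of the $B_i'$ relative to $B_1'$. We fix these positions, the number $n$, and the cubes $B_i\in\supp\tau$ containing $B_i'$. Only a sum over $B_1'$ remains. Since $n\gamma\ge1$, H\"older's inequality bounds it by $\prod_im_i(B_i)^\gamma\le M_\ell(\tau)$. This proves \eqref{step2}.

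\smallskip
\noindent\textbf{Step 3: the nonlinear terms.} By \eqref{W} and \eqref{step2}, the contribution of $\Lambda$ to $b_\ell$ is at most a constant times
\[
w_\ell(\Lambda)\bigg(\sum_{\ell\le K\le L_\Lambda}\Big(\frac\ell K\Big)^{\frac\epsilon2}[y]_{Z_\ell,K}+\sum_{K\ge\ell}\Big(\frac K\ell\Big)^\epsilon[y]_{Y,K}\bigg).
\]
By \eqref{step1}, its $L^r_\sigma$-norm is $\les r^{n_0/2}w_\ell(\Lambda)[y]_{V_\ell,\ell}$. We sum over $\Lambda\ne*$, multiply by $\one_G$, and integrate. As $G\in\F_\ell$, this gives the second term of the bound.

\smallskip
\noindent\textbf{Step 4: the leaves.} A $K$-index of a leaf is a pair $(B,Q)$ of cubes in $\D_K$. For such an index, $M_\ell=\nu_\ell(B)^\gamma$ and
\[
y^{\ell,*}_{(B,Q)}=\Pj_Qz_B,\qquad z_B=\sum_{\xi_j\in B}\varepsilon_jz_{j,\ell}.
\]
By Lemma \ref{LEM:Str} (i), $\|z_{j,\ell}\|_{Z_\ell}\les c_{j,\ell}$. We apply Lemma \ref{LEM:max} to the sets $\{j:\xi_j\in B\}$, with $B$ any dyadic cube. It shows that
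\[
\|z_B\|_{Z_\ell}\le\Theta\rho\,\nu_\ell(B)^{\gamma+\frac1r}\quad\text{for all }B,\qquad\text{where }\|\Theta\|_{L^r(\Omega)}\les r^{\frac12}.
\]
Hence $\sup_K[y^{\ell,*}]_{Z_\ell,K}\les\Theta\rho|\nu_\ell|^{1/r}$.

Lemma \ref{LEM:rand} for free solutions bounds the $L^r(\Omega)$-norm of $\|\Pj_Qz_B\|_{Y_Q}$ by $Cr^{1/2}(\ell/K)^{2\epsilon}\rho\,\nu_\ell(B)^{1/2}$. Since $(\frac12-\gamma)r=3$, it follows that
\[
\big\|[y^{\ell,*}]_{Y,K}\big\|_{L^r(\Omega)}\les r^{\frac12}(\ell/K)^{2\epsilon}\rho|\nu_\ell|^{\frac1r}.
\]
We multiply by $(K/\ell)^\epsilon$ and sum over $K\ge\ell$. This completes the proof.
\end{proof}

\subsection{The trilinear estimate}
The estimates in this subsection hold for every choice of signs. Fix $\ell_0\le\ell<K$. For a multiset $\Gamma$ of lengths $\ge K$ and a $K$-index $\alpha$, set
\[
U^\Gamma_\alpha=\sum_{\ell'\le\ell_0}\ \sum_{\Lambda:\,\Lambda^K=\Gamma}y^{\ell',\Lambda}_\alpha,\qquad
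\{U^\Gamma\}=\bigg(\sum_{\alpha=(\tau,Q)}\Big(\frac{\|U^\Gamma_\alpha\|_p+\|U^\Gamma_\alpha\|_{Y_Q}}{M(\tau)}\Big)^r\bigg)^{\frac1r}.
\]

\begin{lemma}\label{LEM:back}
We have $\sum_\Gamma w_K(\Gamma)(K/\ell)^{\frac\epsilon4|\Gamma|}\{U^\Gamma\}\les\beta_K$.
\end{lemma}

\begin{proof}
Recall that $M_{\ell'}\le M$ and $\|\cdot\|_p\les\|\cdot\|_{Z_{\ell'}}$. If $\Gamma=\Lambda^K$ is not empty, then \eqref{W} gives
\[
w_K(\Gamma)(K/\ell)^{\frac\epsilon4|\Gamma|}\le(\ell'/K)^{\frac\epsilon4}W_{\ell',K}(\Lambda).
\]
By the triangle inequality, these $\Gamma$ contribute $\les\sum_{\ell'<K}(\ell'/K)^{\epsilon/4}b_{\ell',K}\les\beta_K$. The same bound holds for the $Y$-part of $\{U^\emptyset\}$, thanks to the factor $(K/\ell')^\epsilon$ in $b_{\ell',K}$.

For the $L^p$-part of $\{U^\emptyset\}$, put $x_{\ell',\alpha}=\sum_\Lambda\|y_\alpha^{\ell',\Lambda}\|_{Z_{\ell'}}/M_{\ell'}(\tau)$. Then $\|x_{\ell',\alpha}\|_{\ell^r_\alpha}\le b_{\ell',K}$. Since $\gamma p\ge1$ and $\sum_{\ell'}\nu_{\ell'}=\mu$, we have $\sum_{\ell'}M_{\ell'}(\tau)^p\le n_0M(\tau)^p$. Lemma \ref{LEM:LP} therefore gives
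\[
\|U^\emptyset_\alpha\|_p\les M(\tau)\sup_{\ell'\le\ell_0}x_{\ell',\alpha}\le M(\tau)\Big(\sum_{\ell'<K}x_{\ell',\alpha}^r\Big)^{\frac1r}.
\]
We conclude by taking the $\ell^r$-norm in $\alpha$.
\end{proof}

\begin{proposition}\label{PROP:tri}
For every $K$, we have $\displaystyle a_K\les\beta_K^2\sum_{\ell<K}\frac\ell K\,b_{\ell,K}$.
\end{proposition}

\begin{proof}
Consider a triple of trees with labels $\Lambda_i$ and largest scale $\ell<K$, and let $\Gamma_i=\Lambda_i^K$. By Definition \ref{DEF:tree}, this triple produces trees of scale $K$ exactly when the $\Gamma_i$ contain in total fewer than $k$ lengths $>K$, and
\begin{equation}\label{alt}
\ell=K/2\qquad\text{or}\qquad|\Gamma_1|+|\Gamma_2|+|\Gamma_3|\ge k .
\end{equation}
This condition depends only on $\ell$ and the $\Gamma_i$. Since $\epsilon k/4=s_c+\frac32$, both alternatives in \eqref{alt} imply
\begin{equation}\label{gain}
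\Big(\frac K\ell\Big)^{s_c+\frac12}\les\frac\ell K\prod_{i=1}^3\Big(\frac K\ell\Big)^{\frac\epsilon4|\Gamma_i|}.
\end{equation}

We single out the first of the three trees that has scale $\ell$. Suppose that it is $\tr_1$; the other two cases are identical, with $\ell_0=\ell/2$ for the trees that precede it. Fix $\ell$, $\Lambda_1$, $\Gamma_2$, $\Gamma_3$, and the length $L$ of the new vertex. These determine the new label $\Lambda$, and
\begin{equation}\label{newlabel}
w_K(\Lambda)=(L/K)^\epsilon\prod_{i=1}^3w_K(\Gamma_i).
\end{equation}
The contribution of these choices to $y^{K,\Lambda}_\alpha$, $\alpha=(\tau,Q)$, is a sum of terms
\[
\mp i\,\Pj_Q\I\Big(y^{\ell,\Lambda_1}_{\alpha_1}\,\overline{U^{\Gamma_2}_{\alpha_2}}\,U^{\Gamma_3}_{\alpha_3}\Big).
\]
Here the $\alpha_i=(\tau_i,Q_i)$ are $K$-indices, $\tau=[\tau_1+\tau_2+\tau_3]$, and the interaction $(Q_1,Q_2,Q_3,Q)$ has length $L$. By Lemma \ref{LEM:geom}, each $\alpha$ arises from $O(1)$ triples $(\alpha_1,\alpha_2,\alpha_3)$. Each triple gives $O(1)$ indices $\alpha$.

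We apply Lemma \ref{LEM:tri} with $i=1$, together with \eqref{Mprod} and the bound $K^{s_c}\|\cdot\|_{p_0}\le(K/\ell)^{s_c}\|\cdot\|_{Z_\ell}$. The $[\,\cdot\,]_{V_K,K}$-norm of the contribution is then
\[
\les\Big(\frac KL\Big)^{2\epsilon}\Big(\frac K\ell\Big)^{s_c+\frac12}[y^{\ell,\Lambda_1}]_{Z_\ell,K}\{U^{\Gamma_2}\}\{U^{\Gamma_3}\}.
\]
We multiply by \eqref{newlabel} and insert \eqref{gain}. The sum over $L\ge K$ converges. The sums over $\Gamma_2$ and $\Gamma_3$ are bounded by Lemma \ref{LEM:back}. By \eqref{W}, the sum over $\Lambda_1$ is at most $b_{\ell,K}$.
\end{proof}

\subsection{Summation of the expansion}

\begin{proposition}\label{PROP:main}
Let $\delta_0>0$. There are $C,c>0$, depending only on $d$ and $\delta_0$, with the following property. Outside a set of probability at most $C\exp(-c\rho_T^{-1/n_0})$, the problem \eqref{NLS} with data \eqref{finite} has a solution $u\in\X(I)$ with $\|u\|_p\le\delta_0$.
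\end{proposition}

\begin{proof}
Let $\delta=c_1r^{-n_0/4}$, where $c_1=c_1(d,\delta_0)$ is small. Define
\[
G_K=\{\beta_{K'}\le\delta\text{ for all }K'\le K\}\in\F_K,\qquad G=\bigcap_KG_K,\qquad x_K=\|\one_{G_K}b_K\|_{L^r(\Omega)}.
\]
Each $x_K$ is finite, and $x_K=0$ below the smallest scale of a leaf. Since $G_K\subset G_\ell$ for $\ell<K$, Propositions \ref{PROP:tri} and \ref{PROP:scale} give
\begin{equation}\label{rec}
\|\one_{G_K}a_K\|_{L^r(\Omega)}\les\delta^2\sum_{\ell<K}\frac\ell Kx_\ell,\qquad
x_K\le Cr^{\frac{n_0}2}\rho|\nu_K|^{\frac1r}+\frac12\sum_{\ell<K}\frac\ell Kx_\ell .
\end{equation}
By Young's inequality and $\sum_K|\nu_K|=1$, we obtain $(\sum_Kx_K^r)^{1/r}\les r^{n_0/2}\rho$.

Outside $G$, let $K$ be the first scale with $\beta_K>\delta$. Then $G_\ell$ holds for all $\ell<K$, so $\sum_\ell\one_{G_\ell}b_\ell^r>\delta^r$. By Chebyshev's inequality,
\[
\PP(G^c)\le(C_1r^{n_0}\rho)^r .
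\]
We choose $r=(eC_1\rho)^{-1/n_0}$, so that the right-hand side equals $e^{-r}$. This choice is allowed when $\rho$ is small, and otherwise there is nothing to prove.

It remains to construct the solution on $G$. Since there are finitely many leaves, $|\nu_K|=O(1/K)$ for large $K$. Thus \eqref{rec} also gives $\sum_Kx_K<\infty$, and hence $\sum_Ka_K<\infty$ on $G$. For $K>\max_j|\xi_j|$, all the $\xi_j$ lie in $2^d$ cubes of $\D_K$, so there are only $O(1)$ different $K$-indices.

Let $y^{\ell,\Lambda}$ be the sum of the $u_\tr$ with scale $\ell$ and label $\Lambda$. By the preceding remarks and Lemma \ref{LEM:Str}, the series
\[
u=\sum_{\ell,\Lambda}y^{\ell,\Lambda}
\]
converges absolutely in $\X(I)$. The leaves add up to $S(t)u_0$. Each triple of pairs $(\ell_i,\Lambda_i)$ is assigned exactly one scale in Definition \ref{DEF:tree}. After summation over $Q$, it contributes exactly
\[
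\mp i\,\I\big(y^{\ell_1,\Lambda_1}\,\overline{y^{\ell_2,\Lambda_2}}\,y^{\ell_3,\Lambda_3}\big).
\]
By Strichartz's estimate, the sum over all triples converges absolutely in $C(I;L^2)$. Therefore $u=S(t)u_0\mp i\I(|u|^2u)$.

Finally, we apply Lemma \ref{LEM:back} with $\ell_0=\ell=K/2$ and $K$ large. There are $O(1)$ indices and $M\le1$, so
\[
\Big\|\sum_{\ell'<K}\sum_\Lambda y^{\ell',\Lambda}\Big\|_p\les\beta_K\le\delta .
\]
Letting $K\to\infty$ gives $\|u\|_p\le\delta_0$.
\end{proof}

\section{Proofs of Theorems \ref{THM:1} and \ref{THM:2}}\label{SEC:6}

H\"older's inequality gives
\begin{equation}\label{diff}
\big\||u|^2u-|v|^2v\big\|_{p_0'}\les\big(\|u\|_p^2+\|v\|_p^2\big)\|u-v\|_{p_0}.
\end{equation}
By Strichartz's estimate, there is thus $\delta_0=\delta_0(d)$ such that any two solutions in $\X(I)$ with $L^p$-norm at most $\delta_0$ satisfy
\begin{equation}\label{stab}
\|u-v\|_{L^\infty_tL^2_x}+\|u-v\|_{p_0}\les\|u(0)-v(0)\|_{L^2}.
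\end{equation}
Subdividing $I$, we obtain uniqueness in $\X(I)$. If $u\in\X([0,\infty))$, then $|u|^2u\in L^{p_0'}$, and so $S(-t)u(t)$ converges in $L^2$ as $t\to\infty$.

Suppose first that the $g_j=\varepsilon_j$ are uniform signs and that $\sum_j\|f_j\|_{H^{s_c}}^2<\infty$. The series \eqref{data} converges in $L^2(\Omega;L^2)$, and hence almost surely \cite{Kah}. Let
\[
u_0^n=\sum_{j\le n}\varepsilon_je^{i\xi_j\cdot x}\one_{[1/n,n]}(|D|)f_j .
\]
Along a deterministic subsequence, $u_0^n\to u_0^\omega$ in $L^2$ almost surely. Truncation does not increase $\rho_T$. We apply Proposition \ref{PROP:main} and Fatou's lemma along this subsequence. Outside a set of probability at most $C\exp(-c\rho_T^{-1/n_0})$, infinitely many of these data have a solution $u^n\in\X(I)$ with $\|u^n\|_p\le\delta_0$.

By \eqref{stab}, these solutions converge in $C(I;L^2)\cap L^{p_0}$. The limit $u$ satisfies $\|u\|_p\le\delta_0$, and by \eqref{diff} it solves \eqref{NLS} with data $u_0^\omega$. This argument applies to any $0<T\le\infty$. Since $\rho_T\to0$ as $T\to0$, both theorems follow for signs.

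In general, $(g_j)$ has the same law as $(\varepsilon_jg_j)$, where the signs are independent of $(g_j)$. We condition on $(g_j)$ and apply the above to the profiles $g_jf_j$. This proves Theorem \ref{THM:1} (i).

Let $\tilde\rho_T$ be the quantity \eqref{rho} for the profiles $g_jf_j$. The ratio $\tilde\rho_T^{\,2}/\rho_T^2$ is a convex combination of the $|g_j|^2$. Under \eqref{subG}, Jensen's inequality gives $\E\exp(c_0\tilde\rho_T^{\,2}/\rho_T^2)\le2$, and so
\[
\PP\big(\tilde\rho_T>\rho_T^{1/2}\big)\le2e^{-c_0/\rho_T}.
\]
This proves Theorem \ref{THM:1} (ii) and Theorem \ref{THM:2}, with $\kappa=\frac1{2n_0}$. \qed

\begin{proof}[Proof of Corollary \ref{COR}]
By \eqref{fQ}, \eqref{cond}, and the bounded overlap, $\sum_Q|g_Q|^2\|f_Q\|_{H^{s_c}}^2$ has finite expectation. Hence Theorem \ref{THM:1} applies. If $\ell_Q\les\jb{\xi}^a$ on $\supp\psi_Q$, the sum in \eqref{cond} is $\les\|\phi\|_{H^{as_c}}^2$.

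If $\phi\in H^s$, then the data $u_0^n$ are almost surely bounded in $H^s$, and they converge in $H^s$. The usual persistence of regularity argument, based on
\[
\|\jb{\nabla}^s(|u|^2u)\|_{p_0'}\les\|u\|_p^2\|\jb{\nabla}^su\|_{p_0},
\]
bounds $\jb{\nabla}^su^n$ uniformly in $L^{p_0}$, provided that $\delta_0$ is small in terms of $s$. Thus $\jb{\nabla}^su\in L^{p_0}$, and Duhamel's formula gives $u\in C(I;H^s)$.
\end{proof}

\section{Proof of Theorem \ref{THM:3}}\label{SEC:7}

By a weak solution on $(0,T)$, we mean a function $u\in L^p((0,T)\times\R^d)$ such that
\begin{equation}\label{weak}
\iint\Big(u\,\overline{(i\partial_t+\Delta)\Psi}\mp|u|^2u\,\overline\Psi\Big)\,dx\,dt=i\jb{u_0,\Psi(0)}
\end{equation}
for all $\Psi\in C_c^\infty([0,T);\mathcal S(\R^d))$.

Choose distinct cubes $Q_n\in\mathcal Q$, with centers $\xi_n$ and sides $\ell_n$, such that $\sum_nw_{Q_n}<\infty$ and $\ell_n+|\xi_n|\ge2^n$. Let $\varphi\ne0$ be a Schwartz function with Fourier support in $\{|\xi|<\frac12\}$, and set
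\[
\phi=\sum_n\phi_n,\qquad \phi_n=\ell_ne^{i\xi_n\cdot x}\varphi(\ell_nx).
\]
Then $\ell_n^{d-2}\|\phi_n\|_{L^2}^2=\|\varphi\|_{L^2}^2$, so $\phi$ has the required summability. The norms $\|\phi_n\|_{H^{-1}}$ decay geometrically, so $\phi^\omega\in H^{-1}$ almost surely.

Suppose that $u$ is a weak solution on $(0,T)$ with data $\phi^\omega$, where $T<\infty$. Take $\chi\in C_c^\infty([0,T))$ with $\chi(0)=1$, and use $\Psi=\ell_n^{d-2}\chi(\ell_n^2t)S(t)\phi_n$ in \eqref{weak}. After a change of variables,
\begin{equation}\label{test}
|g_{Q_n}|\,\|\varphi\|_{L^2}^2\le C\int_0^T\!\!\int_{\R^d}\big(|u_n|+|u_n|^3\big)\jb{x}^{-d-1}\,dx\,dt ,
\end{equation}
where $C$ does not depend on $n$ and
\[
u_n(t,x)=\ell_n^{-1}u\big(\ell_n^{-2}t,\ \ell_n^{-1}x+2\ell_n^{-2}t\xi_n\big).
\]
We have $\|u_n\|_p\le\|u\|_p$. For fixed $R$, the integral of $|u_n|^p$ over $(0,T)\times\{|x|\le R\}$ equals the integral of $|u|^p$ over the tube
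\[
\big\{0<t<T\ell_n^{-2},\ |x-2t\xi_n|\le R/\ell_n\big\}.
\]
Since $\ell_n+|\xi_n|\to\infty$, the intersection of this tube with any fixed compact set has measure tending to zero. Hence the integral tends to zero.

As $p>3$, it follows that the right-hand side of \eqref{test} tends to zero, so that $g_{Q_n}\to0$. By the second Borel--Cantelli lemma, this event has probability zero.

For the last assertion, let $s<as_c$ and take $w_Q=\jb{\xi_Q}^{2s}\ell_Q^{2-d}$. Then $\inf_Qw_Q=0$, and the function $\phi$ above belongs to $H^s$. \qed

\end{document}
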